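# On the sections of flat bundles with algebraic holonomy

Claude

*Autonomous unpublished manuscript*

**Résumé.** Un fibré plat sur un complexe fini, dont la fibre est une variété algébrique complexe lisse simplement connexe et dont l'holonomie est algébrique, admet une section sur un revêtement fini de la base. On en déduit le théorème de Deligne–Sullivan pour les automorphismes polynomiaux.

**Abstract.** Consider a flat bundle over a finite complex whose fibre is a smooth simply connected complex variety and whose holonomy consists of algebraic automorphisms. We show that it has a continuous section over a finite covering of the base. The holonomy is not assumed to lie in an algebraic group. We deduce that flat bundles with holonomy in the group of polynomial automorphisms of $\mathbb C^n$ are virtually trivial, which extends the theorem of Deligne and Sullivan on linear holonomy. In particular, the Chern numbers of a compact complex manifold with a polynomial atlas vanish. The proof rests on a Hasse principle for sections of fibrations, valid in the presence of Frobenius weights.

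**Contents.** 1. Introduction. 2. Notations, conventions and recollections. 3. The homotopy fixed point attached to a point over a finite field. 4. The Hasse principle for sections. 5. The existence theorem for sections. 6. The flat bundles with polynomial holonomy.

## 1. Introduction

**1.1.** Let $X$ be a complex algebraic variety, $B$ a finite connected CW complex and $\rho:\pi_1(B)\to\operatorname{Aut}(X)$ a homomorphism to the group of algebraic automorphisms. These data define a flat bundle
$$E_\rho:=\widetilde B\times_{\pi_1(B)}X(\mathbb C)\longrightarrow B .$$
The purpose of this article is to decide *whether $E_\rho$ acquires a continuous section on a finite covering of $B$*. A finite orbit of the holonomy would provide one, but in general there is no finite orbit. We first recall what is known.

**1.2.** For a flat complex vector bundle, Chern–Weil theory shows that the rational Chern classes vanish. A. Grothendieck [G] found an arithmetic explanation of this fact. P. Deligne and D. Sullivan [D-S] then proved that such a bundle becomes trivial on a finite covering of $B$. This answers the question when $X=GL_n$ and the holonomy acts by translations. W. Goldman and M. Hirsch [G-H] studied solvable holonomy. I. Chatterji, G. Mislin and C. Pittet [C-M-P] determined the connected complex Lie groups for which the Deligne–Sullivan theorem holds.

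**1.3.** These virtual triviality theorems concern structure groups of **finite dimension**. The group $\operatorname{Aut}(X)$ is often much larger. Already $\operatorname{Aut}(\mathbb C^2)$ contains finitely generated groups of unbounded degree, and finitely generated groups which are not linear [Ma]. The study of which theorems on linear groups survive in $\operatorname{Aut}(X)$ goes back to H. Bass and A. Lubotzky [B-L], who obtained residual finiteness. The question of 1.1 is the case of the Deligne–Sullivan theorem. To our knowledge it has been neither treated nor recorded as a formal conjecture. We prove the following result.

**Theorem (5.1.1).** *Let $\Gamma$ be a finitely generated group acting algebraically on a smooth connected complex variety $X$ with finite fundamental group. There is a subgroup $\Gamma'$ of finite index such that $E_\rho$ has a continuous section for every finite connected CW complex $B$ and every $\rho:\pi_1(B)\to\Gamma'$.*

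Since $\pi_1(B)$ is finitely generated, this answers the question of 1.1 for these varieties. Note that $\Gamma'$ does not depend on $B$.

**1.4.** Applying the theorem to a variety of frames, we obtain the non-linear Deligne–Sullivan theorem.

**Theorem (6.1.1).** *A flat bundle over a finite complex, with fibre $\mathbb C^n$ and holonomy consisting of polynomial automorphisms, becomes trivial on a finite covering of the base.*

**Corollary (6.2.2).** *A compact complex manifold with a polynomial atlas has a finite covering whose tangent bundle is topologically trivial. For a closed real manifold with a polynomial atlas, the same holds for the complexified tangent bundle.*

Thus a compact quotient of $\mathbb C^n$ by a free, properly discontinuous group of polynomial automorphisms has Euler characteristic zero, with **no bound on the degrees**. This may be compared with the theorem of B. Kostant and D. Sullivan on complete affine manifolds [K-S].

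**1.5.** Let us describe the steps of the proof. The first follows Deligne and Sullivan. After reduction to a finite field, a subgroup of finite index fixes a point. Étale homotopy turns this point into a section of the $\ell$-adic completion of $E_\rho$, and two residue characteristics account for all primes $\ell$.

The difficulty is to return to the bundle itself. Sullivan's Hasse principle [S$_1$] says that two maps which become homotopic after completion are homotopic. There is no such principle for the **existence** of sections, as Remark 4.4.2 shows. Our sections have an additional property: they are fixed by Frobenius, whose weights on the homotopy groups are positive. We show that this is enough.

**Theorem (4.4.1).** *Consider a fibration over a finite connected complex, with simply connected fibre of finite type. Suppose that, for every prime $\ell$, its fibrewise $\ell$-adic completion has a section fixed up to homotopy by an expanding self-equivalence. Then the fibration has a section.*

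The proof places all the $\ell$-adic sections in the orbit of one rational section under a unipotent group, and then applies the Chinese remainder theorem. It uses a fibrewise form of the algebraic group of self-equivalences of Sullivan [S$_2$] and C. Wilkerson [W]. The use of positive weights in such groups is familiar from [B-M-S-S]. The integral models are those of T. Ekedahl [E] and G. Horel [H].

**1.6.** For an arbitrary variety we obtain a stable statement.

**Theorem (5.2.1).** *For every non-empty complex variety $X$, the projection $E_\rho\to B$ has a section in the stable homotopy category after passage to a finite covering of $B$.*

We do not know whether there is an actual section when $X$ is singular or has infinite fundamental group. The theorems of 1.3 and 1.4 are false for holomorphic holonomy and over the real numbers (§6.3).

**1.7.** Section 2 collects the published results on which we rely. Sections 3 and 4, one arithmetic and the other topological, are combined in Section 5. Section 6 contains the applications.

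## 2. Notations, conventions and recollections

### 2.1. Spaces and fibrations

**Notation 2.1.1.**

1. A *variety* is a reduced separated scheme of finite type over $\mathbb C$. Its space of complex points has the homotopy type of a finite complex.
2. We work in the $\infty$-category of spaces, so limits and colimits are homotopy limits and colimits.
3. A space is *of finite type* if it is simply connected and its homotopy groups are finitely generated.
4. The letter $B$ denotes a finite connected CW complex with a base point.
5. A fibration over $B$ is viewed as a functor $\mathbf F$ from $B$ to spaces. Its fibre at the base point is $F$, and its space of sections is $\lim_B\mathbf F$. Every functor on spaces can be applied fibrewise.

If $F$ is simply connected, its homotopy groups form local systems $\pi_j$ on $B$. The obstructions to constructing a section lie in the groups $H^{j+1}(B,\pi_j)$. The obstructions to a homotopy between two sections lie in the groups $H^j(B,\pi_j)$.

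### 2.2. The $\ell$-adic homotopy type

Let $Z$ be a space or a noetherian scheme. We write $Z^\wedge_\ell$ for the limit of the pro-$\ell$ completion of its homotopy type, or of its étale homotopy type. The following properties are classical ([A-M], [S$_1$], [F], [Mor]).

**Theorem 2.2.1.** *The construction $Z\mapsto Z^\wedge_\ell$ is a functor with the following properties.*

1. *It sends isomorphisms on $\mathbb F_\ell$-cohomology to equivalences, and the spectrum of a separably closed field to a point.*
2. *There are natural maps $H^*(Z,\mathbb Z/\ell^r)\to H^*(Z^\wedge_\ell,\mathbb Z/\ell^r)$.*
3. *For a variety $X$ there is a natural equivalence $X(\mathbb C)^\wedge_\ell\to X^\wedge_\ell$, compatible with these maps and with Artin's comparison isomorphism.*
4. *For a space $T$ of finite type, $T\to T^\wedge_\ell$ is the usual completion. It identifies $\pi_j(T^\wedge_\ell)$ with $\pi_j(T)\otimes\mathbb Z_\ell$, and the maps of (2) are isomorphisms.*

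We also use two results from étale cohomology.

**Theorem 2.2.2** ([SGA 4½], *Théorèmes de finitude*, Appendix). *Let $f:\mathcal X\to S$ be the complement of a relative normal crossings divisor in a smooth proper scheme over a noetherian base $S$. If $\ell$ is invertible on $S$, the sheaves $R^if_*\mathbb F_\ell$ are locally constant and their formation commutes with base change.*

**Theorem 2.2.3** ([D], 3.3.5). *Let $Y$ be smooth, separated and of finite type over $\mathbb F_q$, with $\ell\nmid q$. The eigenvalues of the Frobenius endomorphism on $H^i(Y_{\overline{\mathbb F}_q},\mathbb Q_\ell)$ have all their complex absolute values at least $q^{i/2}$.*

### 2.3. The points of a homotopy type with values in a binomial ring

A commutative ring is *binomial* if it is torsion-free and stable under the operations $a\mapsto\binom ak$. Examples are $\mathbb Z$, $\mathbb Z_\ell$ and all commutative $\mathbb Q$-algebras. For a binomial ring $R$, the cochains $C^*(T,R)$ form a cosimplicial binomial $R$-algebra. Mapping spaces between such algebras are taken in the derived sense. Put
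$$T_R:=\operatorname{Map}\big(C^*(T,\mathbb Z),R\big).$$

**Theorem 2.3.1** ([H]; see also [E]). *Let $T$ be of finite type. The evaluation map $T\to T_{\mathbb Z}$ is an equivalence. For every binomial ring $R$, the space $T_R$ is simply connected and $\pi_j(T_R)=\pi_j(T)\otimes R$, naturally in $T$ and $R$.*

The formula for homotopy groups follows by Postnikov induction from the Eilenberg–Moore theorem and the fact that $C^*(K(\mathbb Z,j),\mathbb Z)$ is free on one generator of degree $j$.

If $T$ is of finite type, then $C^*(T,R)\simeq C^*(T,\mathbb Z)\otimes R$. Hence, for every space $T'$,
$$\operatorname{Map}_R\big(C^*(T,R),C^*(T',R)\big)\simeq\operatorname{Map}(T',T_R).\tag{$*$}$$
When $R$ is a $\mathbb Q$-algebra, the binomial condition is empty and we recover the mapping spaces of commutative differential graded algebras of rational homotopy theory.

### 2.4. The Levi decomposition

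**Theorem 2.4.1** (Mostow [Mos]). *Let $G$ be a connected linear algebraic group over $\mathbb Q$, with unipotent radical $U$. Then $G=U\rtimes L$ for a connected reductive $\mathbb Q$-subgroup $L$. For every field $K\supset\mathbb Q$, each semisimple element of $G(K)$ is conjugate into $L(K)$ by an element of $U(K)$.*

The exponential identifies the variety $U$ with an affine space over $\mathbb Q$. Recall also that the rational points of a $\mathbb Q$-torus are Zariski dense.

## 3. The homotopy fixed point attached to a point over a finite field

### 3.1. The expanding self-equivalences

**Definition 3.1.1.** Let $F$ be of finite type. A self-equivalence $\varphi$ of $F^\wedge_\ell$ is **expanding** if, for some embedding $\overline{\mathbb Q}_\ell\hookrightarrow\mathbb C$, all its eigenvalues on the spaces $\pi_j(F)\otimes\mathbb Q_\ell$ have absolute value greater than $1$. A self-equivalence over $B$ of a fibration $\mathbf F^\wedge_\ell$ is expanding if it is so on the fibre.

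**Lemma 3.1.2.** *Suppose that, for some such embedding, all eigenvalues of $\varphi$ on $H^i(F^\wedge_\ell,\mathbb Z_\ell)[1/\ell]$, $i>0$, have absolute value greater than $1$. Then $\varphi$ is expanding.*

**Proof.** The map $\varphi$ acts on $C^*(F^\wedge_\ell,\mathbb Z_\ell)[1/\ell]\simeq C^*(F,\mathbb Q_\ell)$. Represent this action by an automorphism of the minimal model $\Lambda V$. Its linear part on $V^j$ is dual to the action on $\pi_j(F)\otimes\mathbb Q_\ell$.

The automorphism preserves $\Lambda V^{<j}$, and there is an equivariant exact sequence
$$H^j(\Lambda V)\longrightarrow V^j\longrightarrow H^{j+1}(\Lambda V^{<j}).$$
The eigenvalues on the last term are non-empty products of eigenvalues on $V^{<j}$. We conclude by induction on $j$. ∎

### 3.2. The reduction of an action modulo two primes

**Proposition 3.2.1.** *Let $\Gamma$ be a finitely generated group acting on a smooth connected variety $X$. There is a subgroup $\Gamma'$ of finite index such that, for every prime $\ell$:*

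1. *the $\Gamma'$-space $X(\mathbb C)^\wedge_\ell$ has a homotopy fixed point $s_\ell$;*
2. *if $X$ is simply connected, this $\Gamma'$-space has an expanding self-equivalence $\varphi_\ell$ such that $\varphi_\ell s_\ell\simeq s_\ell$ as homotopy fixed points.*

**Proof.** Choose a smooth compactification of $X$ with normal crossings boundary. By spreading out, we find a finitely generated subring $A\subset\mathbb C$ and a model $\mathcal X\to\operatorname{Spec}A$ of the form considered in 2.2.2, with non-empty fibres. We may assume that finitely many generators of $\Gamma$ extend to automorphisms of $\mathcal X$.

Since $\mathcal X$ is flat and separated over $A$, restriction $\operatorname{Aut}_A(\mathcal X)\to\operatorname{Aut}(X)$ is injective. The relations of $\Gamma$ therefore hold on $\mathcal X$, so $\Gamma$ acts on $\mathcal X$. No action on the compactification is needed.

Let $\mathfrak m$ be a maximal ideal of $A$, of residue characteristic $p$. Choose a finite extension $\mathbb F_q$ of $A/\mathfrak m$ and a point $x$ of the finite set $\mathcal X(\mathbb F_q)$. Its stabilizer $\Gamma_x$ has finite index.

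Let $A^{sh}$ be a strict henselization at $\mathfrak m$. It is faithfully flat and ind-étale over $A_{\mathfrak m}$, so there is an $A$-homomorphism $A^{sh}\to\mathbb C$. We obtain $\Gamma$-equivariant morphisms
$$X\longrightarrow\mathcal X_{A^{sh}}\longleftarrow\mathcal X_{\overline{\mathbb F}_q}.$$
For $\ell\ne p$, both are isomorphisms on $\mathbb F_\ell$-cohomology by 2.2.2. By 2.2.1 they give an equivalence of $\Gamma$-spaces
$$X(\mathbb C)^\wedge_\ell\simeq(\mathcal X_{\overline{\mathbb F}_q})^\wedge_\ell .$$
The morphism $x:\operatorname{Spec}\overline{\mathbb F}_q\to\mathcal X_{\overline{\mathbb F}_q}$ is $\Gamma_x$-equivariant, for the trivial action on its source. It therefore defines a homotopy fixed point $s_\ell$.

The Frobenius endomorphism relative to $\mathbb F_q$ commutes with $\Gamma$ and fixes $x$. It is a universal homeomorphism, so it induces an equivariant self-equivalence $\varphi_\ell$ fixing $s_\ell$.

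Suppose that $X$ is simply connected. The maps of 2.2.1(2) are isomorphisms for $X$, hence by naturality for $\mathcal X_{\overline{\mathbb F}_q}$. They identify the action of $\varphi_\ell$ on cohomology with that of Frobenius on étale cohomology. Thus $\varphi_\ell$ is expanding by 2.2.3 and 3.1.2.

Finally, $A$ has maximal ideals of infinitely many residue characteristics. Repeat the construction with a point $x'$ in characteristic $p'\ne p$, and take $\Gamma'=\Gamma_x\cap\Gamma_{x'}$. Every prime $\ell$ differs from $p$ or from $p'$. ∎

## 4. The Hasse principle for sections

In §§4.1–4.3 we fix a fibration $\mathbf F$ over $B$. Its fibre is of finite type and has only finitely many non-zero homotopy groups. We put
$$\Pi:=\bigoplus_j\pi_j(F)\otimes\mathbb Q .$$

### 4.1. The functor of sections

For a binomial ring $R$, put
$$\mathcal S(R):=\lim_B\mathbf F_R .$$
This is the space of augmentations of the diagram of $R$-algebras $C^*(\mathbf F,R)$. By 2.3.1, $\mathcal S(\mathbb Z)$ is the space of sections of $\mathbf F$.

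**Lemma 4.1.1.**

1. *The functor $\mathcal S$ commutes with finite products and with filtered unions of binomial rings.*
2. *Let $R=R_1\times_{R_3}R_2$, where the $R_i$ are binomial and the images of $R_1$ and $R_2$ generate $R_3$ additively. Then $\mathcal S(R)\simeq\mathcal S(R_1)\times_{\mathcal S(R_3)}\mathcal S(R_2)$.*

**Proof.** Since $B$ is finite, $\lim_B$ commutes with filtered colimits as well as with limits. It is therefore enough to check the statements for $R\mapsto F_R$, and this can be done on homotopy groups. The first follows at once from 2.3.1.

For the second, $R_3$ is flat over $\mathbb Z$. Hence the sequence
$$0\to R\to R_1\oplus R_2\to R_3\to0$$
remains exact after tensoring with $\pi_j(F)$. We compare it with the Mayer–Vietoris sequence of the homotopy fibre product. ∎

### 4.2. The algebraic group of fibrewise self-equivalences

For a commutative $\mathbb Q$-algebra $R$, let $\mathcal G(R)$ be the space of automorphisms of the diagram of $R$-algebras $C^*(\mathbf F,R)$. We reverse the order of composition, so that $\mathcal G(R)$ acts on the left on $\mathbf F_R$ and on $\mathcal S(R)$. Put
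$$G(R):=\pi_0\mathcal G(R).$$

**Proposition 4.2.1.** *The functor $G$ is a linear algebraic group over $\mathbb Q$. Its action on the homotopy groups of the fibre is an algebraic representation on $\Pi$.*

**Proof.** Call *vector group* a functor $R\mapsto W\otimes R$, where $W$ is a finite-dimensional $\mathbb Q$-vector space. We use two elementary facts.

*(a)* In characteristic zero, an additive polynomial map is linear. Hence kernels and cokernels of homomorphisms of vector groups, computed on $R$-points, are vector groups.

*(b)* Let $1\to H'\to H\to H''\to1$ be a sequence of group functors, exact on $R$-points for every $R$, with $H'$ and $H''$ linear algebraic. Lifting the universal point of $H''$ gives an isomorphism of set-valued functors $H\simeq H'\times H''$. Thus $H$ is linear algebraic. If $H$ is commutative and $H',H''$ are vector groups, then $H$ is commutative and unipotent, hence a vector group.

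Let $\mathbf F_k$ be the $k$-th fibrewise Postnikov truncation, $E_k$ its total space and $\mathcal G_k$ the corresponding functor. We prove by induction that $\pi_0\mathcal G_k$ is linear algebraic and that $\pi_i\mathcal G_k$ is a vector group for $i\ge1$. For $k=1$ all these groups are trivial.

For $k\ge2$ put
$$W^i:=H^i(E_{k-1},\pi_k\otimes\mathbb Q),$$
and let $\kappa\in W^{k+1}$ be the $k$-invariant. Since $B$ is finite and the fibre is of finite type, $W^i$ is finite-dimensional and $H^i(E_{k-1},\pi_k\otimes R)=W^i\otimes R$.

By $(*)$, an endomorphism of $C^*(\mathbf F_k,R)$ is a map $\mathbf F_k\to(\mathbf F_k)_R$ over $B$. By the usual description of maps between Postnikov stages, the space of these maps is the space of triples consisting of:

- an endomorphism $f$ of $C^*(\mathbf F_{k-1},R)$;
- an endomorphism $a$ of the local system of $R$-modules $\pi_k\otimes R$;
- a homotopy between the images of the $k$-invariant under $f$ and under $a$.

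The passage to $(f,a)$ respects composition, and an endomorphism is invertible exactly when $f$ and $a$ are. We therefore have a homomorphism
$$\mathcal G_k(R)\longrightarrow\mathcal G_{k-1}(R)\times\operatorname{Aut}_B(\pi_k\otimes R).$$
Its fibre over the identity is the space of self-homotopies of the $k$-invariant, whose $i$-th homotopy group is $W^{k-i}\otimes R$. On cochains these automorphisms add cocycles to the generators of degree $k$, so their composition is addition, also for $i=0$.

The functor $R\mapsto\operatorname{Aut}_B(\pi_k\otimes R)$ is the centralizer of the monodromy, hence is linear algebraic. On components, the image of our homomorphism is the subgroup $H(R)$ defined by $f(\kappa)=a(\kappa)$ in $W^{k+1}\otimes R$. This is a closed condition, so $H$ is linear algebraic by induction. The homotopy sequence, natural in $R$, reads
$$\cdots\to\pi_1\mathcal G_k(R)\to\pi_1\mathcal G_{k-1}(R)\to W^k\otimes R\to\pi_0\mathcal G_k(R)\to H(R)\to1 .$$
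The groups $\pi_i\mathcal G_k(R)$ are commutative for $i\ge1$. Facts (a) and (b) now complete the induction.

Finally, an element of $G(R)$ acts additively on $\Pi\otimes R'$, naturally in the $R$-algebra $R'$. This action is linear because we are in characteristic zero. Being natural in $R$, it defines an algebraic representation. ∎

### 4.3. The section fixed by a self-equivalence

**Lemma 4.3.1.** *Let $K$ be a field of characteristic zero. Let $g\in G(K)$ have no eigenvalue equal to $1$ on $\Pi\otimes K$. Then $g$ has exactly one fixed point $s(g)$ in $\pi_0\mathcal S(K)$. Every element of $G(K)$ commuting with $g$ fixes $s(g)$.*

**Proof.** Represent $g$ by a self-equivalence of $\mathbf F_K$ over $B$. Its mapping torus is a fibration over $B\times S^1$ with fibre $F_K$. A section over $B$ extends to $B\times S^1$ exactly when its homotopy class is fixed by $g$.

The endomorphism $g-1$ of the local system $\pi_j\otimes K$ is invertible. The Wang sequence gives
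$$H^*(B\times S^1,\pi_j\otimes K)=0\qquad\text{for all }j.$$
By obstruction theory, the fibration over $B\times S^1$ has exactly one homotopy class of sections. This proves existence and uniqueness. The last assertion follows from uniqueness. ∎

By uniqueness, $s(g)$ is compatible with extension of $K$. Write the identity component as $G^0=U\rtimes L$, as in 2.4.1.

**Proposition 4.3.2.** *For every prime $\ell$, let $g_\ell\in G^0(\mathbb Q_\ell)$ have all its eigenvalues on $\Pi\otimes\mathbb Q_\ell$ of absolute value greater than $1$, for some embedding $\overline{\mathbb Q}_\ell\hookrightarrow\mathbb C$. Then there are a class $s_0\in\pi_0\mathcal S(\mathbb Q)$, **independent of $\ell$**, and elements $u_\ell\in U(\mathbb Q_\ell)$ such that*
$$s(g_\ell)=u_\ell\,s_0\quad\text{in }\pi_0\mathcal S(\mathbb Q_\ell).$$

**Proof.** Let $h_\ell$ be the semisimple part of $g_\ell$. It commutes with $g_\ell$ and has the same eigenvalues, so $s(h_\ell)=s(g_\ell)$. By 2.4.1, choose $u_\ell\in U(\mathbb Q_\ell)$ such that
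$$h'_\ell:=u_\ell^{-1}h_\ell u_\ell\in L(\mathbb Q_\ell).$$

Let $Z$ be the connected centre of $L$. The group $L$ acts on the invariant subspace $\Pi^Z$ through the connected semisimple group $L/Z$, hence with determinant $1$. All eigenvalues of $h'_\ell$ on this subspace have absolute value greater than $1$. It follows that $\Pi^Z=0$.

Thus all weights of the torus $Z$ on $\Pi$ are non-trivial. Since $Z(\mathbb Q)$ is Zariski dense, it contains an element $t$ with no eigenvalue $1$ on $\Pi$. Put $s_0:=s(t)$.

The element $h'_\ell$ commutes with $t$, so it fixes $s_0$. Consequently $h_\ell$ fixes $u_\ell s_0$, and $u_\ell s_0=s(h_\ell)=s(g_\ell)$. ∎

### 4.4. The passage from $\ell$-adic sections to an integral section

**Theorem 4.4.1.** *Let $\mathbf F$ be a fibration over $B$ with fibre of finite type. Suppose that, for every prime $\ell$, the fibration $\mathbf F^\wedge_\ell$ has a section $s_\ell$ and an expanding self-equivalence $\varphi_\ell$ over $B$ with $\varphi_\ell s_\ell\simeq s_\ell$. Then $\mathbf F$ has a section.*

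**Proof.** A section of the Postnikov truncation in any degree at least $\dim B$ lifts to $\mathbf F$. The hypotheses pass to truncations. We may therefore use the notation of §§4.1–4.3.

*Step 1: the $\ell$-adic data.* Completion induces an equivalence of diagrams
$$C^*(\mathbf F^\wedge_\ell,\mathbb Z_\ell)\simeq C^*(\mathbf F,\mathbb Z_\ell).$$
Evaluation on $s_\ell$ gives an augmentation of this diagram, hence a class $\bar s_\ell\in\pi_0\mathcal S(\mathbb Z_\ell)$. The map $\varphi_\ell$ gives an automorphism of the diagram fixing that class. After inverting $\ell$, we obtain $g_\ell\in G(\mathbb Q_\ell)$ fixing the image of $\bar s_\ell$ in $\pi_0\mathcal S(\mathbb Q_\ell)$.

The evaluation map $F^\wedge_\ell\to F_{\mathbb Z_\ell}$ is equivariant and induces the identity of $\pi_j(F)\otimes\mathbb Z_\ell$. Thus $g_\ell$ and $\varphi_\ell$ have the same eigenvalues. Replacing $\varphi_\ell$ by a positive power, we may assume that $g_\ell\in G^0(\mathbb Q_\ell)$. By 4.3.1 and 4.3.2, the image of $\bar s_\ell$ is $u_\ell s_0$.

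*Step 2: a polynomial family of sections.* Identify $U$ with $\operatorname{Spec}\mathbb Q[x]$, where $x=(x_1,\dots,x_m)$, so that $u_\ell\in\mathbb Q_\ell^m$. Applying the universal point of $U$ to $s_0$ gives a class
$$\sigma\in\pi_0\mathcal S(\mathbb Q[x]).$$
Its value at $u_\ell$ is the image of $\bar s_\ell$.

For $N\ge1$ put
$$P_N:=\{f\in\mathbb Q[x]\ :\ f(\mathbb Z_\ell^m)\subset\mathbb Z_\ell\text{ for all }\ell\nmid N\}.$$
These rings are binomial. They form a filtered family under divisibility of $N$, with union $\mathbb Q[x]$. By 4.1.1(1), $\sigma$ comes from a class $\sigma_N\in\pi_0\mathcal S(P_N)$ for some $N\ge2$.

*Step 3: the primes dividing $N$.* Evaluation at the points $u_\ell$ defines the binomial ring
$$R:=P_N\times_{\prod_{\ell\mid N}\mathbb Q_\ell}\prod_{\ell\mid N}\mathbb Z_\ell
=\{f\in P_N\ :\ f(u_\ell)\in\mathbb Z_\ell\text{ for all }\ell\mid N\}.$$
The ring $P_N$ contains $\mathbb Z[1/N]$, which is dense in $\prod_{\ell\mid N}\mathbb Q_\ell$. Hence 4.1.1(2) applies. The classes $\sigma_N$ and $(\bar s_\ell)_{\ell\mid N}$ have the same image over $\prod_{\ell\mid N}\mathbb Q_\ell$. It follows that $\mathcal S(R)$ is non-empty.

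Polynomials are continuous and $\mathbb Z_\ell$ is open in $\mathbb Q_\ell$. Therefore $R$ is the increasing union of the binomial rings
$$R_r:=\{f\in P_N\ :\ f(u_\ell+\ell^r\mathbb Z_\ell^m)\subset\mathbb Z_\ell\text{ for all }\ell\mid N\}.$$
By 4.1.1(1), some $\mathcal S(R_r)$ is non-empty.

The Chinese remainder theorem provides $a\in\mathbb Z[1/N]^m$ lying in $u_\ell+\ell^r\mathbb Z_\ell^m$ for every $\ell\mid N$. For $f\in R_r$, the rational number $f(a)$ is integral at every prime. Evaluation at $a$ is thus a ring homomorphism $R_r\to\mathbb Z$. Hence $\mathcal S(\mathbb Z)$ is non-empty. ∎

**Remark 4.4.2.** The self-equivalences **cannot be omitted**. Let $B$ be the connected sum of four copies of $\mathbb{CP}^2$, and let $V$ be the $SU(2)$-bundle with $c_2(V)=1$. The bundle $\mathbb P(V)$ is pulled back from $BS^1\to BSU(2)$. It has a section exactly when $c_2(V)=-y^2$ for some $y\in H^2(B,\mathbb Z)$, that is, when
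$$y_1^2+y_2^2+y_3^2+y_4^2=-1$$
has an integer solution. Its $\ell$-adic completion has a section exactly when this equation has a solution in $\mathbb Z_\ell$. There are solutions in every $\mathbb Z_\ell$ and none in $\mathbb Z$.

## 5. The existence theorem for sections

### 5.1. The case of a finite fundamental group

**Theorem 5.1.1.** *Let $\Gamma$ be a finitely generated group acting on a smooth connected variety $X$ with finite fundamental group. There is a subgroup $\Gamma'$ of finite index such that $E_\rho$ has a continuous section for every finite connected CW complex $B$ and every $\rho:\pi_1(B)\to\Gamma'$.*

**Proof.** Suppose first that $X$ is simply connected. Take $\Gamma'$, $s_\ell$ and $\varphi_\ell$ as in 3.2.1. Pulling them back along the map from $B$ to the classifying space of $\Gamma'$ gives the hypotheses of 4.4.1 for $E_\rho$.

In general, the universal covering $\widetilde X$ is a smooth variety by the Riemann existence theorem, and automorphisms of $X$ lift to algebraic automorphisms of $\widetilde X$. We may assume that $\Gamma$ acts faithfully. The group $\widetilde\Gamma$ of all lifts of its elements is an extension of $\Gamma$ by the finite covering group. It is finitely generated, hence residually finite [B-L].

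Apply the first case to $\widetilde\Gamma$ and $\widetilde X$. Shrink the resulting subgroup of finite index so that it meets the covering group trivially. It then maps isomorphically onto a subgroup $\Gamma'$ of finite index in $\Gamma$. Every $\rho$ with values in $\Gamma'$ lifts, and a section of the bundle with fibre $\widetilde X$ projects to a section of $E_\rho$. ∎

**Corollary 5.1.2.** *Let $\Gamma$ be a group with a finite classifying space, acting on a variety $X$ as above. A subgroup of finite index has a homotopy fixed point in $X(\mathbb C)$.*

**Proof.** Take for $B$ the finite covering of this classifying space corresponding to $\Gamma'$. ∎

### 5.2. The case of an arbitrary variety

**Theorem 5.2.1.** *Let $\Gamma$ be a finitely generated group acting on a non-empty variety $X$. There is a subgroup $\Gamma'$ of finite index such that, for every $B$ and every $\rho:\pi_1(B)\to\Gamma'$, the map $\Sigma^\infty_+E_\rho\to\Sigma^\infty_+B$ has a right inverse. In particular, $h^*(B)\to h^*(E_\rho)$ is split injective for every generalized cohomology theory $h^*$.*

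**Proof.** Replace $X$ by a connected component of its smooth locus and $\Gamma$ by the stabilizer of that component. Take $\Gamma'$ as in 3.2.1.

Let $T$ be the unreduced suspension of $X(\mathbb C)$, based at one cone point. It has the homotopy type of a simply connected finite complex. The other cone point defines the map $e$ in an equivariant cofibre sequence
$$\Sigma^\infty_+X(\mathbb C)\longrightarrow\mathbb S\xrightarrow{\ e\ }\Sigma^\infty T .$$
Regard $e$ as an element of $M:=\pi_0\lim_B\Sigma^\infty T$, which is a finitely generated abelian group.

Apply the functor $(-)^\wedge_\ell$ to the square defining the suspension. The homotopy fixed point $s_\ell$ then gives an equivariant homotopy between the two cone points of $T^\wedge_\ell$. Since $T\to T^\wedge_\ell$ is an $\mathbb F_\ell$-homology equivalence, $e$ vanishes in
$$\pi_0\lim_B(\Sigma^\infty T)^\wedge_\ell=M\otimes\mathbb Z_\ell .$$
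This holds for every $\ell$, so $e=0$. Thus $\Sigma^\infty_+X(\mathbb C)\to\mathbb S$ has a right inverse as a map of local systems of spectra on $B$. Taking the colimit over $B$ proves the theorem. ∎

## 6. The flat bundles with polynomial holonomy

### 6.1. The triviality theorem

**Theorem 6.1.1.** *Let $\Gamma$ be a finitely generated group of polynomial automorphisms of $\mathbb C^n$. There is a subgroup $\Gamma'$ of finite index with the following property. For every $B$ and every $\rho:\pi_1(B)\to\Gamma'$, the vertical tangent bundle of $E_\rho$ is trivial, and there is a homeomorphism $E_\rho\simeq B\times\mathbb C^n$ over $B$ which is a polynomial isomorphism on each fibre.*

**Proof.** The Jacobian determinant of a polynomial automorphism is constant, so it defines a character $J:\Gamma\to\mathbb C^\times$. Put $\delta(\gamma):=\operatorname{diag}(J(\gamma),1,\dots,1)$. The formula
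$$\gamma\cdot(z,g):=\big(\gamma(z),\,D\gamma(z)\,g\,\delta(\gamma)^{-1}\big)$$
defines an algebraic action on the smooth simply connected variety $\mathbb C^n\times SL_n$. Choose $\Gamma'$ as in 5.1.1 for this action. Shrink it so that the finitely generated abelian group $J(\Gamma')$ is torsion-free. Then $J|_{\Gamma'}=\exp\circ j$ for a homomorphism $j:\Gamma'\to\mathbb C$.

A section of the associated bundle consists of a section $z$ of $E_\rho$ and an isomorphism $g$ from the flat vector bundle defined by $\delta\circ\rho$ onto $z^*T^v$. Here $T^v$ is the vertical tangent bundle. The deformation $\exp(tj)$, $0\le t\le1$, shows that this flat vector bundle is topologically trivial. Hence $z^*T^v$ is trivial. Since $z$ is a homotopy equivalence, $T^v$ is trivial too.

It remains to identify $E_\rho$ with $z^*T^v$. Take flat local trivializations with transition maps $\gamma_{ik}$, and write the section locally as $z_i$. The formulas
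$$\gamma^t_{ik}(b)(v):=t^{-1}\big(\gamma_{ik}(z_k(b)+tv)-z_i(b)\big)\quad(t>0),\qquad
\gamma^0_{ik}(b):=D\gamma_{ik}(z_k(b))$$
define a continuous cocycle on $B\times[0,1]$. It takes values in the group of polynomial automorphisms, with the compact-open topology. At $t=1$ it defines $E_\rho$, and at $t=0$ it defines $z^*T^v$. Homotopy invariance of fibre bundles gives the required isomorphism. ∎

For linear holonomy we recover the theorem of [D-S].

### 6.2. The manifolds with a polynomial atlas

**Definition 6.2.1.** A **polynomial atlas** on a real or complex manifold is an atlas whose changes of chart are locally restrictions of polynomial automorphisms of $\mathbb R^n$ or $\mathbb C^n$. The inverses of these automorphisms are required to be polynomial.

**Corollary 6.2.2.** *Let $M$ be a closed connected manifold of positive dimension with a polynomial atlas.*

1. *In the complex case, $TM$ becomes topologically trivial on a finite covering. The rational Chern classes of positive degree and the Euler characteristic of $M$ vanish.*
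2. *In the real case, $TM\otimes\mathbb C$ becomes trivial on a finite covering. The rational Pontryagin classes of positive degree vanish, and so does the signature if $M$ is oriented.*

**Proof.** A polynomial automorphism is determined by its germ at a point. The atlas therefore defines a holonomy homomorphism $\rho$ and an equivariant developing map, which is a local diffeomorphism. In the real case, complexify the holonomy and compose the developing map with $\mathbb R^n\subset\mathbb C^n$.

The developing map is a section $z$ of $E_\rho$. Its differential identifies $z^*T^v$ with $TM$, respectively with $TM\otimes\mathbb C$. Apply 6.1.1 to the image of $\rho$. The assertions about characteristic classes follow because pull-back to a finite covering is injective on rational cohomology. ∎

### 6.3. The counterexamples in the holomorphic and real cases

**Example 6.3.1.** The holomorphic automorphisms
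$$(z,w)\mapsto(z+1,w),\qquad(z,w)\mapsto(z+i,e^{-2\pi iz}w)$$
of $\mathbb C^2$ commute. They define a flat bundle over the torus $C=\mathbb C/(\mathbb Z+i\mathbb Z)$. Along the section induced by $z\mapsto(z,0)$, its vertical tangent bundle is the sum of a trivial line bundle and a theta line bundle $\Theta$ of degree one. It is therefore non-trivial on every finite covering, and 6.1.1 fails for holomorphic holonomy.

The product of two copies of this action preserves the simply connected variety $\mathbb C^2\times(\mathbb C^2\setminus\{0\})$, where the second factor carries the two coordinates $w$. The resulting bundle over $C\times C$ is fibre homotopy equivalent to the sphere bundle of $\operatorname{pr}_1^*\Theta\oplus\operatorname{pr}_2^*\Theta$. Its rational Euler class is non-zero, so it has no section on any finite covering. Thus 5.1.1 also fails for holomorphic holonomy.

**Example 6.3.2.** J. Milnor [Mi] constructed flat oriented real plane bundles with non-zero Euler number over closed surfaces. The external sum of two of them, with the zero section removed, has simply connected fibre $\mathbb R^4\setminus\{0\}$ and no section on any finite covering. Hence 5.1.1 and 6.1.1 fail for the real points of real varieties.

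## List of notations

| Symbol | Meaning | Section |
|---|---|---|
| $E_\rho$ | flat bundle with holonomy $\rho$ | 1.1 |
| $Z^\wedge_\ell$ | $\ell$-adic homotopy type | 2.2 |
| $T_R$ | points of $T$ with values in $R$ | 2.3 |
| $\Pi$ | total rational homotopy of the fibre | 4 |
| $\mathcal S(R)$ | space of sections with values in $R$ | 4.1 |
| $\mathcal G(R)$, $G$ | fibrewise self-equivalences and their algebraic group | 4.2 |
| $s(g)$ | class of sections fixed by $g$ | 4.3 |
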